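\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newcommand{\fra}{\mathfrak a}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frl}{\mathfrak l}
\newcommand{\frn}{\mathfrak n}
\newcommand{\frp}{\mathfrak p}
\newcommand{\frq}{\mathfrak q}
\newcommand{\frz}{\mathfrak z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\scrC}{\mathscr C}
\newcommand{\scrH}{\mathscr H}
\newcommand{\scrI}{\mathscr I}
\newcommand{\scrR}{\mathscr R}
\newcommand{\caJ}{\mathcal J}
\newcommand{\caN}{\mathcal N}
\newcommand{\caO}{\mathcal O}
\newcommand{\caS}{\mathcal S}
\newcommand{\caT}{\mathcal T}
\newcommand{\caX}{\mathcal X}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
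\newcommand{\pr}{\mathrm{pr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\bil}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Hochschild homology and higher orbital integrals for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of real points of a connected reductive group, and let $\scrH$ be the convolution algebra $\Cc(G)$. We determine the Hochschild homology of $\scrH$ in all degrees. A class is determined by its higher orbital integrals at regular semisimple elements, and we describe exactly which functions occur. In particular the homology is Hausdorff, and it vanishes above the real rank of $G$.

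In degree zero, it follows that a function with vanishing orbital integrals is a finite sum of commutators, with no closure taken. The cocenter of $\scrH$ is therefore the space of orbital integrals, as it is for $p$-adic groups.

The main step is on the Lie algebra, where a harmonic oscillator is used to show that no homology class is supported on the nilpotent cone.
\end{abstract}

\maketitle

\section{Introduction}

This paper computes the Hochschild homology of the convolution algebra of a real reductive group. We begin with the $p$-adic theory, which is the model.

Let $G$ be a reductive $p$-adic group with Hecke algebra $\scrH$. By Harish-Chandra's density theorem, the orbital integrals at regular semisimple elements give an exact sequence
\begin{equation}\label{cocenter}
0\longrightarrow[\scrH,\scrH]\longrightarrow\scrH\stackrel{\Phi}{\longrightarrow}\scrI(G)\longrightarrow0 .
\end{equation}
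This sequence connects homological algebra with harmonic analysis, because the Hattori rank of a finitely generated projective module lies in the cocenter $\scrH/[\scrH,\scrH]$. When the center is compact, the rank of a projective resolution of a finite length module is the class of its Euler-Poincar\'e function, whose orbital integrals give the character on elliptic elements (\cite{ScSt}, \cite{Dat}). The cocenter is the degree zero part of the Hochschild homology $\HH_*(\scrH)$. Blanc and Brylinski \cite{BlBr} identified $\HH_*(\scrH)$ with the homology of $G$ acting on $\scrH$ by conjugation, and used cyclic homology to prove the Selberg principle. The higher groups were then described by Nistor \cite{Ni2} in terms of higher orbital integrals, and by Solleveld \cite{So} in terms of representations.

\medskip

From now on $G$ is the group of real points of a connected reductive group, and $\scrH=\Cc(G)$. Renard \cite{Re} set out to transfer the above picture to this case. For connected groups with a compact Cartan subgroup he constructed the analogues of the Euler-Poincar\'e functions, and he conjectured the equality of the Euler-Poincar\'e, Dirac and elliptic pairings. The missing equality was proved by Huang, Mili\v ci\'c and Sun \cite{HMS}.

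Less is known about the homology in which these functions live. Bouaziz \cite{Bo2} described the space $\scrI(G)$ of orbital integrals by explicit smoothness and jump conditions, and showed that the kernel of $\Phi$ is the \emph{closure} of $[\scrH,\scrH]$. The periodic cyclic theory of $\scrH$ was computed by Nistor \cite{Ni1}, and Song and Tang \cite{ST} used higher orbital integrals to construct cyclic cocycles. To our knowledge, neither the exactness of (\ref{cocenter}) nor the groups $\HH_n(\scrH)$ were known for general $G$. The difficulty is analytic. The homology of a complex of locally convex spaces need not be Hausdorff, and its non-Hausdorff part cannot be detected by distributions. The general results on this question in \cite{AGKL} and \cite{CS} concern actions with finitely many orbits. The closely related cohomology of the adjoint action with smooth coefficients was computed by M\u arcu\c t and Zeiser for $\mathfrak{sl}_2(\bbR)$ and $\mathfrak{sl}_2(\bbC)$ (\cite{MZ1}, \cite{MZ2}).

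Here is our result. For $\gamma$ in the set $G_\reg$ of regular semisimple elements, let $\fra_\gamma$ be the split part of the Cartan subalgebra centralizing $\gamma$. A class $c\in\HH_n(\scrH)$ has a higher orbital integral $\Phi(c,\gamma)$ in the complexified exterior power $\Lambda^n\fra_\gamma$. If $L$ is a Levi subgroup containing $\gamma$, with split center $\fra_L$, then $\fra_\gamma$ projects onto $\fra_L$. Let $\scrI_n(G)$ be the space of conjugation equivariant functions $\gamma\mapsto\varphi(\gamma)\in\Lambda^n\fra_\gamma$ such that, for every $L$, the projection of $\varphi$ to $\Lambda^n\fra_L$ belongs to $\scrI(L)\otimes\Lambda^n\fra_L$. We prove that for every $n\geq0$,
\begin{equation}\label{mainiso}
\Phi:\ \HH_n(\scrH)\stackrel{\sim}{\longrightarrow}\scrI_n(G).
\end{equation}
We also obtain a finite filtration of $\HH_n(\scrH)$ whose graded pieces are explicit spaces of test functions on the Cartan subgroups (Theorem \ref{image}). In degree zero, (\ref{mainiso}) shows that (\ref{cocenter}) is exact for real groups, with $[\scrH,\scrH]$ the algebraic span of the commutators.

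Section \ref{HOI} defines $\Phi$ and sets up descent to Lie algebras. In Section \ref{Flow} we compare compactly supported and Schwartz chains. In Section \ref{Nil} we show that the Euler operator has positive spectrum on the homology of jets along the nilpotent cone. Section \ref{Density} proves injectivity: a class supported on the nilpotent cone would produce an eigenvector of the harmonic oscillator with a non-real eigenvalue. Surjectivity is proved in Section \ref{Image}. Its obstruction is a module over a simple algebra, and is killed by the discriminant. Consequences are drawn in Section \ref{Cons}, and the functional analysis is collected in an appendix.

\medskip

Several ingredients come from earlier work. Higher orbital integrals go back to \cite{BlBr} and \cite{Ni2}. The combination of descent, the $\mathfrak{sl}_2$-triple of the invariant quadratic form, and homogeneity along nilpotent orbits is Harish-Chandra's method for invariant distributions (see \cite{Va}, and \cite{AG2} for a general form). The gradient flow of the norm along adjoint orbits was used to construct homotopies for $\mathfrak{sl}_2(\bbC)$ in \cite{MZ2}. The use of the simple algebra of Weyl group invariant differential operators in invariant analysis is due to Wallach \cite{Wa} and to Levasseur and Stafford \cite{LS}. For surjectivity we start from Bouaziz's theorem in degree zero.

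\section{Hochschild homology and higher orbital integrals}\label{HOI}

\subsection{Notation and structural facts}
Whenever $G$ acts on itself, $G$ is as in the introduction. In statements about the Lie algebra $\frg$ we allow $G$ to be any subgroup of finite index in the real points of a possibly disconnected reductive group. This class contains the identity component $G^0$ and the centralizers of semisimple elements. Lie algebras are real, while functions and exterior powers are complex.

Fix a Cartan involution $\theta$, with maximal compact subgroup $K$ and decomposition $\frg=\frk\oplus\frp$. Fix a symmetric form $B$ on $\frg$, invariant under $G$ and $\theta$, positive definite on $\frp$ and negative definite on $\frk$. Put $(X,Y)=-B(X,\theta Y)$ and $|X|^2=(X,X)$. The space $\caX=G/K$ carries its Riemannian measure, and the Haar measure on $G$ is the corresponding one, with $K$ of volume $1$.

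Let $p_1,\dots,p_\ell$ be algebraically independent homogeneous generators of the algebra of $G^0$-invariant real polynomials on $\frg$. Their common zero set is the nilpotent cone $\caN\subset[\frg,\frg]$. Let $q=q_G$ be the average over $G/G^0$ of $\sum_i p_i^{2a/\deg p_i}$, where $a$ is a common multiple of the degrees. This is a non-negative invariant homogeneous polynomial with zero set $\caN$.

An element $x$ of $G$ or $\frg$ is called regular if its centralizer in $\frg$ is a Cartan subalgebra $\frh$. The group $H=\exp\frh$ is the product of a compact torus and of $\exp\fra$, where $\fra=\fra_x$ is the split part of $\frh$. We write $\log_H:H\to\fra$ for the projection, and give $H$ the Haar measure defined by $B$. We call $\dim\fra$ the split rank of $\frh$. Finally, $D(x)$ is the determinant on $\frg/\frh$ of $1-\Ad(x)$ if $x\in G$, and of $\ad(x)$ if $x\in\frg$.

\subsection{The complex}
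Let $(Y_i)$ be an orthonormal basis of $\frp$, and let $\iota_i$ be contraction with $Y_i$. For a smooth representation $V$ of $G$, put
\[
C_n(G,V)=(\Lambda^n\frp\otimes V)^K,\qquad \partial=-\sum_i\iota_i\otimes Y_i .
\]
This is the complex of $(\frg,K)$-homology. We denote its homology by $H_n(G,V)$. It is the space of cycles modulo actual boundaries, with the quotient topology. Averaging over $K$ projects $C_*(G^0,V)$ onto $C_*(G,V)$.

The Hochschild homology of $\scrH$ is defined by the Hochschild complex with chain spaces $\Cc(G^{n+1})$. By \cite{BlBr} it is the differentiable homology of $G$ acting on $\Cc(G)$ by conjugation, and by \cite{BW} differentiable homology is $(\frg,K)$-homology. Thus
\begin{equation}\label{BB}
\HH_n(\scrH)\simeq H_n(G,\Cc(G)),
\end{equation}
and we work with the right-hand side.

If $\Sigma$ is a $G$-manifold, a chain $c\in C_n(G,\Cc(\Sigma))$ is a $K$-equivariant map $\Sigma\to\Lambda^n\frp$. For $x\in\Sigma$, define an $n$-vector field $c_x$ on $\caX$ by
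\[
c_x(gK)=g_*\,c(g^{-1}x).
\]
Using the measure on $\caX$, we regard $c_x$ as a smooth current of dimension $n$. In this way chains are identified with the $G$-equivariant smooth families of such currents whose support in $\caX\times\Sigma$ is compact modulo $G$. The boundary of the current $c_x$ is $(\partial c)_x$. Invariant functions and invariant differential operators on $\Sigma$ act on the complex.

\subsection{Higher orbital integrals}
Let $\Sigma$ be $G$ or $\frg$, and let $x\in\Sigma$ be regular, with $H$ and $\fra$ as above. Choose a smooth map $b:\caX\to\fra$ such that $b(hy)=b(y)+\log_H(h)$ for $h\in H$. Such a map is exhibited below. We view $\eta\in\Lambda^n\fra^*$ as a constant form on $\fra$, and define $O(c,x)$ and $\Phi(c,x)$ in $\Lambda^n\fra$ by
\begin{equation}\label{defO}
\bil{\eta}{O(c,x)}=\int_{H\backslash G}\bil{b^*\eta}{c_x}(gK)\,d\dot g,
\qquad \Phi(c,x)=|D(x)|^{1/2}\,O(c,x).
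\end{equation}
The integrand has compact support, since the orbit of $x$ is closed. Let $\chi$ be a cut-off function for the proper action of $H$ on $\caX$, so that $\int_H\chi(hy)\,dh=1$. Then the integral is the value of the current $c_x$ on $\chi\,b^*\eta$. In particular it does not change if $G$ is replaced by $G^0$.

Since $H$ is unimodular, Stokes' formula holds on $H\backslash\caX$ for $H$-invariant forms and currents. Hence $O(\cdot,x)$ vanishes on boundaries. Two choices of $b$ differ by an $H$-invariant map, so the corresponding forms $b^*\eta$ differ by the differential of an $H$-invariant form. For a cycle $c$, the value $O(c,x)$ is therefore independent of $b$, and $O(c,gx)=\Ad(g)O(c,x)$. For $n=0$ we recover the usual orbital integrals. We write $\scrI(G)$ for the space of functions $\Phi(f,\cdot)$, $f\in\scrH$.

Let $P=LN$ be a parabolic subgroup with $\theta$-stable Levi factor $L$. Let $\fra_L$ be the split part of the center of $\frl$, and let $\log_L:L\to\fra_L$ be the usual homomorphism. If $x$ lies in $L$ or $\frl$, the orthogonal projection $\fra_x\to\fra_L$ gives an inclusion $\Lambda^n\fra_L^*\subset\Lambda^n\fra_x^*$. For $\eta\in\Lambda^n\fra_L^*$, let $c_\eta$ be the scalar function obtained by projecting $c$ orthogonally to $\Lambda^n\fra_L$ and applying $\eta$. For a function $f$ on $G$ or on $\frg$, put respectively
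\[
f^P(l)=\delta_P(l)^{1/2}\int_N f(lu)\,du,\qquad f^P(X)=\int_\frn f(X+U)\,dU .
\]

\begin{lemma}\label{constant}
With suitably normalized measures, for every cycle $c$, every $\eta\in\Lambda^n\fra_L^*$ and every regular $x$ lying in $L$ or $\frl$,
\[
\bil{\eta}{\Phi(c,x)}=\Phi^L\big((c_\eta)^P,x\big),
\]
where $\Phi^L$ is the ordinary normalized orbital integral for $L$.
\end{lemma}

\begin{proof}
The map $b_P(luK)=\log_L(l)$ from $\caX$ to $\fra_L$ transforms under $H$ in the same way as the $\fra_L$-component of $b$. We may therefore assume that this component is $b_P$. The form $b^*\eta=b_P^*\eta$ is then $P$-invariant, and the differential of $b_P$ at the origin is the orthogonal projection $\frp\to\fra_L$. So the integrand of (\ref{defO}) at $g=luk$ is $c_\eta((lu)^{-1}\cdot x)$. The usual change of variables in the integral over $N$ gives the formula.
\end{proof}

If $\frh$ is $\theta$-stable and $L$ is the centralizer of $\fra$, then $\fra_L=\fra$ and we can take $b=b_P$. By conjugation, a map $b$ with bounded differential exists for every $\frh$.

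For this $L$, the lemma computes all of $\Phi(c)$ on $\frh_\reg$. Let $u\in S(\frg_\bbC)^G$, viewed as a differential operator with constant coefficients, and let $u_\frl$ and $u_\frh$ be its orthogonal projections to $S(\frl_\bbC)$ and $S(\frh_\bbC)$. As $u$ has weight zero under $\fra$, we have $u-u_\frl\in\frn S(\frg_\bbC)$, and so $(uf)^P=u_\frl f^P$. Harish-Chandra's formula $\Phi^L(u_\frl f)=u_\frh\Phi^L(f)$ (\cite{Va}, Part I) now gives
\begin{equation}\label{radial}
\Phi(uc)=u_\frh\,\Phi(c)\quad\text{on }\frh_\reg .
\end{equation}

\begin{defi}
The space $\scrI_n(G)$ consists of the functions $\varphi$ on $G_\reg$, with $\varphi(\gamma)\in\Lambda^n\fra_\gamma$, such that:
\begin{enumerate}
\item $\varphi(g\gamma g^{-1})=\Ad(g)\varphi(\gamma)$ for all $g\in G$;
\item for every Levi subgroup $L$, including $G$, and every $\eta\in\Lambda^n\fra_L^*$, the function $\bil{\eta}{\varphi}$ on $L\cap G_\reg$ is the restriction of an element of $\scrI(L)$.
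\end{enumerate}
\end{defi}

By Lemma \ref{constant}, $\Phi$ maps $\HH_n(\scrH)$ to $\scrI_n(G)$, and $\scrI_0(G)=\scrI(G)$.

\begin{thm}\label{Main}
For every $n\geq0$, the map $\Phi:\HH_n(\scrH)\to\scrI_n(G)$ is bijective.
\end{thm}

The two halves of this statement are Theorems \ref{injective} and \ref{image}.

\subsection{Descent}\label{descent}
We recall Harish-Chandra's descent (\cite{Va}; \cite{Bo1}, \S2; \cite{Bo2}, \S2). Let $s$ be a semisimple element of $\Sigma=G$ or $\frg$, and let $Z$ be its centralizer in $G$. After conjugating $s$, we may assume that $Z$ is $\theta$-stable. Put $U=\{X\in\frz:\ q_Z(X)<\epsilon\}$, and define $e_s(X)=s\exp X$ or $s+X$ according to the case. For small $\epsilon$, the map $e_s$ induces a diffeomorphism of $G\times_ZU$ onto an open subset $\Omega_s$ of $\Sigma$. For $X\in U$, the element $e_s(X)$ is regular if and only if $X$ is regular in $\frz$. They then have the same Cartan subalgebra, and
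\[
|D(e_s(X))|^{1/2}=j(X)\,|D^Z(X)|^{1/2},
\]
with $j$ smooth, positive and $Z$-invariant on $U$. However the numbers $\epsilon$ are chosen, the sets $\Omega_s$ cover $\Sigma$, and this covering has a subordinate locally finite partition of unity by smooth invariant functions.

The next statement is a form of Shapiro's lemma.

\begin{lemma}\label{shapiro}
There is a quasi-isomorphism $r:C_*(G,\Cc(\Omega_s))\to C_*(Z,\Cc(U))$ such that $O(rc,X)=O(c,e_s(X))$ for every cycle $c$ and every regular $X\in U$.
\end{lemma}

\begin{proof}
Put $K_Z=K\cap Z$, $\caX_Z=Z/K_Z$ and $\frq=\frp\cap\frz^\perp$. The Mostow decomposition $\caX\simeq Z\times_{K_Z}\frq$ makes $\caX$ a $Z$-equivariant vector bundle $\pi:\caX\to\caX_Z$. A chain on $G\times_ZU$ is the same as a $Z$-equivariant family $(c_X)_{X\in U}$ of smooth currents on $\caX$, with total support compact modulo $Z$. Define $(rc)_X=\pi_*c_X$.

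View smooth currents as forms twisted by the orientation bundle, so that $\pi_*$ is integration along the fibers. Filter by the degree along $\caX_Z$, and restrict to the fiber over the origin. Up to the orientation character, a graded piece is the space of $K_Z$-invariants in the tensor product of an exterior power of $(\frp\cap\frz)^*$ with the complex of compactly supported forms along $\frq$ on $\frq\times U$. The Poincar\'e lemma with compact supports and parameters shows that $r$ is a quasi-isomorphism on each graded piece. The filtration is finite, so $r$ is a quasi-isomorphism. The formula for $O$ follows by choosing $b$ and $\chi$ to be pulled back from $\caX_Z$.
\end{proof}

\begin{cor}\label{local}
Suppose that every cycle of $C_*(Z^0,\Cc(\frz))$ with vanishing higher orbital integrals is a boundary. Then the same is true of $C_*(G,\Cc(\Omega_s))$.
\end{cor}

\begin{proof}
If $O(c)=0$, then $rc=\partial c'$ with $c'\in C_*(Z^0,\Cc(\frz))$. Average $c'$ over $K_Z$. Then multiply it by a smooth function of $q_Z$ which is supported in $U$ and equals $1$ on the compact support of $rc$. This shows that $rc$ is a boundary in $C_*(Z,\Cc(U))$, and Lemma \ref{shapiro} applies.
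\end{proof}

\section{Compact support and rapid decay}\label{Flow}

Let $\caS_b(\frg)$ be the space of Schwartz functions on whose support $q$ is bounded. We compare it with $\Cc(\frg)$ by integrating along a flow which follows the orbits to infinity.

\begin{prop}\label{compare}
The inclusion $C_*(G,\Cc(\frg))\subset C_*(G,\caS_b(\frg))$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
The quotient complex consists of germs at infinity, so operators defined outside a ball can act on it. We construct a null-homotopic automorphism of this complex.

Put $m(X)=[\theta X,X]\in\frp$, so that $(m(X),Y)=([Y,X],X)$ for $Y\in\frp$. If $m(X)=0$, then $\ad(X)$ is a normal operator. Hence $m$ does not vanish on $\caN\setminus\{0\}$. For $X\neq0$, set $y(X)=m(X)/|X|^2$ and $v(X)=[y(X),X]$. The map $y$ is $K$-equivariant, so $hc=y\wedge c$ is an operator on the quotient complex. A direct computation gives
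\[
\mathsf L c:=(\partial h+h\partial)c=dc(v)+Ac,\qquad Ac=-\sum_i\iota_i\big((Y_i\cdot y)\wedge c\big),
\]
where $Y_i$ differentiates the coordinates of $y$. The function $A$ is smooth and homogeneous of degree $0$, with values in $\mathrm{End}(\Lambda\frp)$. It remains to prove that $\mathsf L$ is bijective on germs.

Fix $R>0$. As $X$ tends to infinity in $\{q<R+1\}$, the limit points of $X/|X|$ lie in $\caN$. So there are $\rho\geq1$ and $\alpha>0$ such that $|m(X)|^2\geq\alpha|X|^4$ on
\[
\Omega=\{X:\ q(X)<R+1,\ |X|>\rho\}.
\]
The field $v$ is homogeneous of degree $1$, so it has a complete flow $\phi_t$ on $\frg\setminus\{0\}$. It is tangent to the orbits, and $(v(X),X)=|m(X)|^2/|X|^2$. Therefore, for $t\geq0$, the flow preserves $\Omega$ and satisfies $|\phi_tX|\geq e^{\alpha t}|X|$ there.

Define $U_t(X)\in\mathrm{End}(\Lambda\frp)$ by $U_0=1$ and $\frac{d}{dt}U_t(X)=U_t(X)A(\phi_tX)$. The operators $c\mapsto U_t\cdot(c\circ\phi_t)$ form a semigroup with generator $\mathsf L$. On $\Omega$, the function $A$, all its derivatives, and the derivatives of positive order of $v$ are bounded. By Gronwall's lemma, $U_t$ and each derivative of positive order of $U_t$ and $\phi_t$ are $O(e^{Ct})$, uniformly on $\Omega$, with $C$ depending on the order. If $c$ is a Schwartz chain, each derivative of $c$ at $\phi_tX$ is $O((e^{\alpha t}|X|)^{-M})$ for every $M$. Hence, for $c$ supported in $\{q\leq R\}$, the integral
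\[
(\mathsf Gc)(X)=-\int_0^\infty U_t(X)\,c(\phi_tX)\,dt
\]
defines a smooth $K$-equivariant function on $\Omega$, rapidly decreasing with all its derivatives. It vanishes where $q>R$, and we extend it by zero to $\{|X|>\rho\}$. Its germ depends only on the germ of $c$, and $\mathsf L\mathsf Gc=\mathsf G\mathsf Lc=c$ on $\Omega$. Since $R$ is arbitrary, $\mathsf L$ is bijective.
\end{proof}

The invariant measure on a regular orbit in $\frg$ is tempered (\cite{Va}, Part I). For each Cartan subalgebra, fix a map $b$ with bounded differential. Then (\ref{defO}) extends $O(\cdot,X)$ continuously to $C_n(G,\caS(\frg))$. By density, the extension vanishes on boundaries.

\section{Homology along the nilpotent cone}\label{Nil}

In this section $G$ is connected and semisimple, of dimension $d>0$. Put $\caS=\caS(\frg)$, let $\caS_0$ be the subspace of functions vanishing to infinite order on $\caN$, and let $\caJ=\caS/\caS_0$. The dilations
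\[
R_tf(X)=t^{d/2}f(tX)\qquad(t>0)
\]
commute with $G$ and preserve $\caS_0$. Their generator $E$ is the Euler vector field plus $d/2$.

We use the following facts about Schwartz spaces of Nash manifolds (\cite{AG1}; \cite{CS}, \S\S6--8).
\begin{enumerate}
\item[(S1)] If $\Omega\subset\frg$ is open and semialgebraic, then $\caS(\Omega)$ is the space of elements of $\caS$ vanishing to infinite order outside $\Omega$. The Schwartz space of a product is the completed tensor product of the Schwartz spaces.
\item[(S2)] (Borel's lemma.) Let $\caO\subset\Omega$ be a closed Nash submanifold with normal bundle $\nu$. Filter $\caS(\Omega)$ by the order of vanishing along $\caO$. The graded pieces are the spaces $\caS(\caO,\Sym^k\nu^*)$, and $\caS(\Omega)/\caS(\Omega\setminus\caO)$ is the projective limit of the quotients of $\caS(\Omega)$ by the steps of the filtration.
\item[(S3)] (Shapiro's lemma.) Let a linear Nash group $G'$ act transitively on $\caO$, let $e\in\caO$, and let $\mathcal E$ be the bundle attached to a finite dimensional representation $\mathcal E_e$ of $G'_e$ of moderate growth. Then
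\[
H_*(G',\caS(\caO,\mathcal E))\simeq H_*\big(G'_e,\mathcal E_e\otimes|{\det}_{T_e\caO}|\big).
\]
On both sides, homology means Lie algebra homology relative to a maximal compact subgroup.
\end{enumerate}

\begin{lemma}\label{weights}
Let $\caO\subset\frg$ be a nilpotent orbit, of codimension $r$. Then the homology $H_*(G,\caS(\caO,\Sym^k\nu^*))$ is finite dimensional, and the eigenvalues of $E$ on it lie in $k+\frac r2+\frac12\bbZ_{\geq0}$.
\end{lemma}

\begin{proof}
The first assertion follows from (S3). Complete $e\in\caO$ to an $\mathfrak{sl}_2$-triple with semisimple element $h$, taking $h=0$ if $e=0$. Let $m_1,\dots,m_r\geq0$ be the highest weights of this triple on $\frg$. Then $\dim\caO=\sum m_i=d-r$. The eigenvalues of $h$ are the $m_i$ on $\frg_e$, and the $-m_i$ on $\nu_e=\frg/[\frg,e]$.

Let $G'=G\times\bbR_{>0}$ act on $\frg$ by $(g,t)X=t^{-1}\Ad(g)X$. For $\lambda\in\bbC$, twist the action of $G'$ on $\caS(\caO,\Sym^k\nu^*)$ by the character $t^{d/2-\lambda}$. The resulting complex for $G'$ is the cone of $E-\lambda$ on the complex for $G$. By (S3), its homology is that of
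\[
\Big(\Lambda(\frg'_e/\frk_e)\otimes\Sym^k\nu_e^*\otimes|{\det}_{[\frg,e]}|\otimes t^{d/2-\lambda}\Big)^{K_e},
\]
where the maximal compact subgroup $K_e$ of $G'_e$ is chosen in the centralizer of the triple in $G$.

The element $w=(h/2,1)$ of $\frg'_e$ is fixed by $K_e$. By Cartan's formula its action on this complex is null-homotopic. Its eigenvalues are the $m_i/2$ and $0$ on $\frg'_e$, and the $1+m_i/2$ on $\nu_e^*$. Its trace on $[\frg,e]$ is $\frac12\sum m_i-\dim\caO=-\frac12(d-r)$. Thus its eigenvalues on the complex lie in
\[
k+\tfrac r2-\lambda+\tfrac12\bbZ_{\geq0}.
\]
If this set does not contain $0$, the complex is acyclic, and $E-\lambda$ is invertible on the homology for $G$.
\end{proof}

Order the nilpotent orbits $\caO_1,\caO_2,\dots$ by increasing dimension. There are finitely many, and each has positive codimension. Let $\Omega^j$ be the complement of the first $j$ of them. By (S1), $\caJ$ has a finite filtration with quotients $\caS(\Omega^{j-1})/\caS(\Omega^j)$. By (S2), Lemma \ref{weights} and Lemma \ref{positive}(1), the complex of each quotient is positive in the sense of the appendix. Lemma \ref{positive}(2) then gives the following result.

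\begin{prop}\label{jets}
The space $H_n(G,\caJ)$ is Hausdorff. It is the topological product of the generalized eigenspaces of $E$. These are finite dimensional, and the eigenvalues lie in $\frac12\bbZ_{>0}$.
\end{prop}

\section{Injectivity of the higher orbital integrals}\label{Density}

\begin{thm}\label{Lie}
Let $G$ be connected. In each of the complexes $C_*(G,\caS(\frg))$ and $C_*(G,\Cc(\frg))$, a cycle whose higher orbital integrals vanish is a boundary.
\end{thm}

We argue by induction on $\dim[\frg,\frg]$. If $\frg$ is abelian, then $\partial=0$ and $O$ is a non-zero multiple of the identity, so there is nothing to prove. In \S\S\ref{away}--\ref{osc} we assume that $\frg$ is semisimple and non-zero, and we treat Schwartz chains with the notation of Section \ref{Nil}.

\subsection{The complement of the nilpotent cone}\label{away}
The level set $\Gamma=\{q=1\}$ is a closed invariant Nash submanifold of $\frg$. The map $(t,X)\mapsto tX$ is a Nash diffeomorphism $\bbR_{>0}\times\Gamma\to\frg\setminus\caN$.

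\begin{lemma}\label{level}
A cycle $c\in C_n(G,\caS(\Gamma))$ such that $O(c,X)=0$ for all regular $X\in\Gamma$ is a boundary. In particular $H_n(G,\caS(\Gamma))$ is Hausdorff.
\end{lemma}

\begin{proof}
Choose $\kappa\in\Cc(\bbR_{>0})$ with $\kappa(1)=1$. Extend $c$ to $\frg\setminus\caN$ as a homogeneous function of degree $0$, and multiply by $\kappa(q)$. We get a cycle $\tilde c$ with coefficients in $\caS_b(\frg)$, and $O(\tilde c)=0$. By Proposition \ref{compare}, $\tilde c$ is homologous to a compactly supported cycle $c'$.

The cycle $\kappa(q)c'$ has vanishing higher orbital integrals, and its support is disjoint from $\Omega_0$ if the latter is small enough. By a partition of unity, it is a finite sum of such cycles supported in sets $\Omega_s$ with $s\neq0$. The centralizer of such an $s$ has a smaller derived algebra. The induction hypothesis and Corollary \ref{local} show that $\kappa(q)c'$ is a boundary. Hence $\kappa(q)\tilde c$ is the boundary of a Schwartz chain, and we restrict this chain to $\Gamma$.

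The maps $c\mapsto O(c,X)=O(\tilde c,X)$ are continuous, which gives the last assertion.
\end{proof}

Fix $n$ and put
\[
F=H_n(G,\caS(\Gamma)),\qquad V_0=H_n(G,\caS_0),\qquad V=H_n(G,\caS),\qquad \overline V=H_n(G,\caJ).
\]
For $x\in V$ and $t>0$, let $x(t)\in F$ be the restriction of $R_tx$ to $\Gamma$. This is a smooth function of $t$, and $(Ex)(t)=t\frac{d}{dt}x(t)$. It decreases rapidly as $t\to\infty$, because $|X|$ is bounded below on $\Gamma$. For each continuous linear form $\xi$ on $F$, there is a number $A$ such that
\begin{equation}\label{moderate}
\xi(x(t))=O(t^{-A})\quad\text{as }t\to0,\qquad\text{for every }x\in V .
\end{equation}
Indeed, if $c$ represents $x$, then $|\xi(x(t))|$ is bounded by a fixed Schwartz seminorm of $R_tc$.

By (S1), $\caS_0=\caS(\bbR_{>0})\hot\caS(\Gamma)$. Lemma \ref{level} and (\ref{tensor}) show that $x\mapsto x(\cdot)$ identifies $V_0$ with $\caS(\bbR_{>0},F)$. This is the space of smooth $F$-valued functions which decrease rapidly at $0$ and at $\infty$ with all their derivatives. The identification factors through $V$, so $V_0\to V$ is injective. This holds in all degrees, so the connecting maps vanish and we get an exact sequence
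\begin{equation}\label{ses}
0\longrightarrow V_0\longrightarrow V\longrightarrow\overline V\longrightarrow0 .
\end{equation}
By Proposition \ref{jets} and Lemma \ref{three}, $V$ is Hausdorff. Thus (\ref{ses}) is an exact sequence of Fr\'echet spaces.

\subsection{Classes supported on the nilpotent cone}
Let $\caT\subset V$ be the space of classes with vanishing higher orbital integrals. We must show that $\caT=0$. By Lemma \ref{level}, $x\in\caT$ if and only if $x(t)=0$ for all $t$. Hence $\caT\cap V_0=0$, and $\caT$ is stable under $E$. It is also stable under invariant functions which are multipliers of $\caS$. A multiplier vanishing near $\caN$ maps $V$ into $V_0$. Consequently
\begin{equation}\label{kill}
\psi\,\caT=0\quad\text{for every invariant multiplier $\psi$ vanishing near }\caN .
\end{equation}

Choose coordinates on $\frg$ in which $Q(X):=B(X,X)=\sum\varepsilon_ix_i^2$, with $\varepsilon_i=\pm1$, and put $\Delta=\sum\varepsilon_i\,\partial^2/\partial x_i^2$. The space $\caT$ is stable under $\Delta$. To see this, take $\kappa,\kappa_1\in\Cc(\bbR_{>0})$ with $\kappa_1=1$ near the support of $\kappa$. For $x\in\caT$ we get $\kappa(q)\Delta x=\kappa(q)\Delta(\kappa_1(q)x)=0$ by (\ref{kill}). As $\kappa$ is arbitrary, $O(\Delta x)=0$.

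\begin{lemma}\label{lowest}
If $\caT\neq0$, there are $\lambda>0$ and a non-zero $v\in\caT$ such that $Ev=\lambda v$ and $\Delta v=0$.
\end{lemma}

\begin{proof}
The space $\caT$ injects into $\overline V=\prod_\mu\overline V_\mu$, the product of the generalized eigenspaces of $E$. Let $\lambda\in\frac12\bbZ_{>0}$ be the smallest $\mu$ for which some $x\in\caT$ has a non-zero component in $\overline V_\mu$. Applying a power of $E-\lambda$ to such an $x$, we may assume that its component $w\in\overline V_\lambda$ is an eigenvector. We show that $w$ lifts to $\caT$.

Let $\bar x$ be the image of $x$ in $\overline V$. The function $\zeta\mapsto(\lambda-\zeta)(E-\zeta)^{-1}\bar x$ is holomorphic on the half-plane $\Pi=\{\mathrm{Re}\,\zeta<\lambda+\frac12\}$, and its value at $\lambda$ is $w$. It lifts to a holomorphic function $\zeta\mapsto u_\zeta\in V$ (see the appendix). Then
\[
z_\zeta=(E-\zeta)u_\zeta-(\lambda-\zeta)x
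\]
is holomorphic with values in $V_0=\caS(\bbR_{>0},F)$. So
\[
J(\zeta)=\int_0^\infty t^{-\zeta}z_\zeta(t)\,\frac{dt}t
\]
is a holomorphic function from $\Pi$ to $F$. Since $x(t)=0$, we have $z_\zeta(t)=(t\frac d{dt}-\zeta)u_\zeta(t)$. Using the decay of $u_\zeta(t)$ at infinity, we get
\begin{equation}\label{primitive}
t^{-\zeta}u_\zeta(t)=-\int_t^\infty\tau^{-\zeta}z_\zeta(\tau)\,\frac{d\tau}\tau .
\end{equation}
Apply a continuous linear form $\xi$ and let $t$ tend to $0$. By (\ref{moderate}), $\xi(J(\zeta))=0$ when $\mathrm{Re}\,\zeta<-A$, and hence on all of $\Pi$. Since $F$ is Hausdorff, $J=0$.

The equality $J(\lambda)=0$ and (\ref{primitive}) show that $u_\lambda(\cdot)$ belongs to $\caS(\bbR_{>0},F)$. Subtracting the corresponding element of $V_0$ from $u_\lambda$, we obtain $v\in\caT$ with image $w$.

The class $Ev-\lambda v$ lies in $\caT\cap V_0$, so it is zero. The class $\Delta v$ lies in $\caT$ and satisfies $E\Delta v=(\lambda-2)\Delta v$. It vanishes by the minimality of $\lambda$.
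\end{proof}

\subsection{The harmonic oscillator}\label{osc}
The operator
\[
\Delta-Q=\sum_i\varepsilon_i\Big(\frac{\partial^2}{\partial x_i^2}-x_i^2\Big)
\]
is diagonal on Hermite functions, with integer eigenvalues. The Hermite expansion identifies $\caS$ with the space of rapidly decreasing sequences. Hence $\Delta-Q-\mathrm i$, where $\mathrm i=\sqrt{-1}$, is an automorphism of $\caS$. It commutes with $G$, so it is invertible on $V$.

Suppose that $\caT\neq0$, and take $v$ and $\lambda$ as in Lemma \ref{lowest}. For $\kappa\in\Cc(\bbR)$, the function $\kappa(Q)$ is a multiplier of $\caS$, and
\[
\Delta\circ\kappa(Q)=\kappa(Q)\Delta+4\kappa'(Q)E+4Q\kappa''(Q).
\]
It follows that
\[
(\Delta-Q-\mathrm i)\,\kappa(Q)v=\psi(Q)v,\qquad \psi(y)=4y\kappa''(y)+4\lambda\kappa'(y)-(y+\mathrm i)\kappa(y).
\]
The equation $\psi=0$ has an entire solution $\sum a_jy^j$ with $a_0=1$. It is given by $a_{-1}=0$ and
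\[
4(j+1)(j+\lambda)\,a_{j+1}=\mathrm i\,a_j+a_{j-1}.
\]
This recursion can be solved because $\lambda>0$. Choose $\kappa\in\Cc(\bbR)$ equal to this solution near $0$. As $Q$ vanishes on $\caN$, the multiplier $\psi(Q)$ vanishes near $\caN$. By (\ref{kill}), $\psi(Q)v=0$, and therefore $\kappa(Q)v=0$. Now choose $\kappa_1\in\Cc(\bbR)$ equal to $1/\kappa$ near $0$. By (\ref{kill}) again, $v=\kappa_1(Q)\kappa(Q)v=0$. This contradiction shows that $\caT=0$.

\subsection{End of the proof}
Let $\frg=\mathfrak c\oplus\frg'$ be reductive, with center $\mathfrak c$ and derived algebra $\frg'$, and let $G'$ be the derived group of $G$. Then
\[
C_*(G,\caS(\frg))=\Lambda(\mathfrak c\cap\frp)\otimes\big(\caS(\mathfrak c)\hot C_*(G',\caS(\frg'))\big),
\]
and the differential acts on the last factor only. That factor has Hausdorff homology. By (\ref{tensor}), a homology class for $G$ is a Schwartz function on $\mathfrak c$ with values in $\Lambda(\mathfrak c\cap\frp)\otimes H_*(G',\caS(\frg'))$. The symmetric space and the maps $b$ decompose as products. So, up to positive constants, $O$ is obtained by applying the higher orbital integrals of $G'$ to the values of this function. This proves Theorem \ref{Lie} for Schwartz chains.

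Let $c$ be a compactly supported cycle with $O(c)=0$. Then $c=\partial c'$ for a Schwartz chain $c'$. Multiply $c'$ by $\kappa(q)$, where $\kappa\in\Cc(\bbR)$ and $\kappa(q)=1$ on the support of $c$. We see that $c$ is a boundary in $C_*(G,\caS_b(\frg))$, and hence in $C_*(G,\Cc(\frg))$ by Proposition \ref{compare}. This completes the induction and the proof of Theorem \ref{Lie}. \qed

\medskip

We return to the group. By an invariant partition of unity, a cycle on $G$ with vanishing higher orbital integrals is a finite sum of such cycles, each supported in some $\Omega_s$. Theorem \ref{Lie} and Corollary \ref{local} apply to each term. This gives the first half of Theorem \ref{Main}.

\begin{thm}\label{injective}
The map $\Phi:\HH_n(\scrH)\to\scrI_n(G)$ is injective for every $n$.
\end{thm}

\section{The image of the higher orbital integrals}\label{Image}

\subsection{Functions on a Cartan subgroup}
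Let $T$ be a Cartan subgroup of $G$, that is, the group of real points of a maximal torus. Let $\frh$ be its Lie algebra, $\fra$ the split part, and $\Psi$ a positive system of imaginary roots. On regular elements of $T$ and $\frh$, put
\[
\varepsilon_\Psi(\gamma)=\prod_{\alpha\in\Psi}\frac{1-\alpha(\gamma)^{-1}}{|1-\alpha(\gamma)^{-1}|},\qquad
\varepsilon_\Psi(X)=\prod_{\alpha\in\Psi}\frac{\alpha(X)}{|\alpha(X)|}.
\]

\begin{defi}
The space $\scrC_n(T)$ consists of the $N_G(T)$-equivariant maps $\varphi:T_\reg\to\Lambda^n\fra$ such that $\varepsilon_\Psi\varphi$ extends to a smooth compactly supported map on $T$. A cycle $c$ \emph{realizes} $\varphi$ if $\Phi(c)=\varphi$ on $T_\reg$, and $\Phi(c)=0$ on every Cartan subgroup which has split rank at least $\dim\fra$ and is not conjugate to $T$. We define $\scrC_n(\frh)$, and realization by a cycle of $C_n(G,\Cc(\frg))$, in the same way.
\end{defi}

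These spaces do not depend on $\Psi$. We need two known facts in degree zero.
\begin{enumerate}
\item[(O1)] If an element of $\scrI(G)$ vanishes on all Cartan subgroups of split rank greater than $\dim\fra$, its restriction to $T_\reg$ lies in $\scrC_0(T)$. This follows from Harish-Chandra's jump relations (\cite{Bo2}, \S3).
\item[(O2)] Every element of $\scrC_0(T)$ is realized, and so is every element of $\scrC_0(\frh)$ when $G$ is connected. This is the filtered form of Bouaziz's theorem (\cite{Bo1}, \cite{Bo2}; see also \cite{MW}, I.4.2). The statement for $\frg$ also follows from the one for groups with simply connected derived group, by a dilation and the exponential map.
\end{enumerate}

\subsection{Construction of cycles}
\begin{prop}\label{existLie}
If $G$ is connected, every element of $\scrC_n(\frh)$ is realized.
\end{prop}

\begin{proof}
Let $\scrR\subset\scrC_n(\frh)$ be the subspace of realized elements. We first prove that it contains $D\cdot\scrC_n(\frh)$.

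The gradients $\nabla p_i$ with respect to $B$ are equivariant maps $\frg\to\frg$. For $I=\{i_1<\dots<i_n\}$, put $\nabla p_I=\nabla p_{i_1}\wedge\dots\wedge\nabla p_{i_n}$. Given a $K$-invariant $f\in\Cc(\frg)$, consider the chain $c=f\,\pr_\frp(\nabla p_I)$. For regular $X$ we have
\[
c_X=f_X\;\xi_1\wedge\dots\wedge\xi_n ,
\]
where $\xi_k$ is the vector field on $\caX$ generated by $\nabla p_{i_k}(X)$. These elements lie in the Cartan subalgebra of $X$. The fields $\xi_k$ therefore commute, and they preserve $f_X$ and the measure. Hence the current $c_X$ is closed, and by continuity $c$ is a cycle. Since $db(\xi_k)$ is the constant $\pr_{\fra_X}\nabla p_{i_k}(X)$, we get
\begin{equation}\label{wedge}
\Phi(c,X)=\Phi(f,X)\;\pr_{\fra_X}(\nabla p_I(X)).
\end{equation}
By (O2), $\scrR$ contains $\scrC_0(\frh)\,\pr_\fra(\nabla p_I)$.

On $\frh$, the top exterior product $\nabla p_1\wedge\dots\wedge\nabla p_\ell$ is a non-zero constant times the product $\varpi$ of the positive roots, and $D=\pm\varpi^2$. Regard $\varphi\in\scrC_n(\frh)$ as a map to $\Lambda^n\frh$. On $\frh_\reg$ it has a unique expression $\varphi=\sum_I\varphi_I\nabla p_I$. By uniqueness the $\varphi_I$ are $N_G(\frh)$-invariant. Wedging with the complementary product of gradients shows that $\varpi\varphi_I$ is a combination of the coordinates of $\varphi$ with polynomial coefficients. Thus $D\varphi_I\in\scrC_0(\frh)$, and
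\[
D\varphi=\sum_I(D\varphi_I)\,\pr_\fra(\nabla p_I)\in\scrR .
\]

Now let $W$ be the complex Weyl group, and let $\mathscr D^W$ be the algebra of $W$-invariant differential operators on $\frh_\bbC$ with polynomial coefficients. The function $\varepsilon_\Psi$ is locally constant on $\frh_\reg$, and $N_G(\frh)$ acts on $\frh$ through $W$. Hence $\mathscr D^W$ acts on $\scrC_n(\frh)$. The subspace $\scrR$ is stable under $\bbC[\frh]^W$, since a cycle can be multiplied by an invariant polynomial. It is stable under $S(\frh_\bbC)^W$ by (\ref{radial}), applied on every Cartan subalgebra. These two subalgebras generate $\mathscr D^W$ (\cite{LS}, Theorem 5), so $\scrC_n(\frh)/\scrR$ is a $\mathscr D^W$-module.

The annihilator of this module is a two-sided ideal containing $D\neq0$. The algebra $\mathscr D^W$ is simple (\cite{Mo}; see also \cite{Wa}, \cite{LS}). Therefore $\scrC_n(\frh)/\scrR=0$.
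\end{proof}

\begin{prop}\label{existG}
Every element of $\scrC_n(T)$ is realized.
\end{prop}

\begin{proof}
Extend $\varphi\in\scrC_n(T)$ to $G_\reg$ by equivariance, and by zero outside the conjugates of $T$. Using an invariant partition of unity, we may assume that the support of $\varphi$ in $T$ is a compact subset of some $\Omega_s$. With the notation of \S\ref{descent}, put $\varphi'(X)=j(X)^{-1}\varphi(s\exp X)$ for regular $X\in U$, and $\varphi'=0$ outside $U$. This function is $Z$-equivariant.

Let $\frh'$ be a Cartan subalgebra of $\frz$. If it is not $G$-conjugate to $\frh$, then $\varphi'$ vanishes on it. If it is, the restriction of $\varphi'$ belongs to the space $\scrC_n(\frh')$ for the group $Z^0$. Indeed, for small $U$, the function $\varepsilon_\Psi(s\exp X)$ is the product of the corresponding factor for $(\frz,\frh')$ and a smooth nowhere vanishing function. The support is compact in $U$ because $e_s$ is a closed embedding of $U$ in $\Omega_s$.

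Apply Proposition \ref{existLie} to each $Z^0$-conjugacy class of such $\frh'$, and add the cycles. We get a cycle on $\frz$ whose higher orbital integrals agree with $\varphi'$ on all Cartan subalgebras of split rank at least $\dim\fra$. This property is preserved if we average over $K_Z$. It is also preserved if we multiply by a function of $q_Z$ supported in $U$ and equal to $1$ on the support of $\varphi'$. By Lemma \ref{shapiro}, the resulting class comes from a cycle on $\Omega_s$, and that cycle realizes $\varphi$.
\end{proof}

\subsection{The filtration by split rank}
Let $\scrI_n(G)_k$ be the space of elements of $\scrI_n(G)$ which vanish on all Cartan subgroups of split rank greater than $k$. This is a finite increasing filtration, with $\scrI_n(G)_{-1}=0$.

Let $\varphi\in\scrI_n(G)_k$, let $T$ have split rank $k$, and let $L$ be the centralizer of $\fra$, so that $\fra_L=\fra$. Every coordinate of $\varphi|_T$ is the restriction of an element of $\scrI(L)$ which vanishes on the Cartan subgroups of larger split rank. By (O1) for $L$, whose roots on $T$ are the imaginary roots of $G$, we get $\varphi|_T\in\scrC_n(T)$. Apply Proposition \ref{existG} to each conjugacy class of such $T$. This gives a cycle $c$ with $\varphi-\Phi(c)\in\scrI_n(G)_{k-1}$. The same proposition shows that the restrictions $\varphi|_T$ can be prescribed arbitrarily. By induction on $k$ we obtain the second half of Theorem \ref{Main}.

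\begin{thm}\label{image}
The map $\Phi:\HH_n(\scrH)\to\scrI_n(G)$ is surjective. Restriction gives isomorphisms
\[
\scrI_n(G)_k/\scrI_n(G)_{k-1}\simeq\bigoplus_T\scrC_n(T),
\]
where $T$ runs over the conjugacy classes of Cartan subgroups of split rank $k$.
\end{thm}

\begin{example}
If $G$ is a complex group, with Cartan subgroup $T$, then
\[
\HH_n(\scrH)\simeq\big(\Cc(T)\otimes\Lambda^n\fra\big)^{N_G(T)/T}.
\]
If $G=\mathrm{SL}(2,\bbR)$, then $\HH_1(\scrH)$ is the space of $\varphi\in\Cc(\bbR^\times)$ with $\varphi(a^{-1})=-\varphi(a)$, and $\HH_n(\scrH)=0$ for $n\geq2$.
\end{example}

\section{Commutators, characters and index functions}\label{Cons}

We write $\Theta_\pi$ for the character of a representation $\pi$, and we use a dot for the conjugation action of $G$ and $\frg$ on $\scrH$.

\begin{cor}\label{comm}
Let $(X_i)$ be a basis of $\frg$, and let $(k_j)$ be representatives of $K/K^0$. For $f\in\scrH$ the following conditions are equivalent:
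\begin{enumerate}
\item the orbital integrals of $f$ vanish on $G_\reg$;
\item $\Theta_\pi(f)=0$ for every irreducible tempered $\pi$;
\item $f=\sum_iX_i\cdot f_i+\sum_j(k_j\cdot f'_j-f'_j)$ for some $f_i,f'_j\in\scrH$;
\item $f$ is a finite sum of commutators $[a,b]=a*b-b*a$, with $a,b\in\scrH$.
\end{enumerate}
In particular $[\scrH,\scrH]$ is closed and the sequence (\ref{cocenter}) is exact.
\end{cor}

\begin{proof}
The equivalence of (1) and (2) is known. It follows from the Weyl integration formula and the inversion formula of \cite{Bo3}. Invariant distributions are traces, so (4) implies (1).

Assume (1). The $K$-average of $f$ is a boundary by Theorem \ref{injective}, so it lies in $\frp\cdot\scrH$. It differs from the $K^0$-average $f^0$ by a combination of the functions $k_j\cdot f^0-f^0$. Let $\omega\in\frk\,U(\frk)$ be the Laplacian of $K^0$. Its Green function is integrable, and letting it act on $f$ gives $f'\in\scrH$ with $\omega\cdot f'=f-f^0$. This proves (3).

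By the theorem of Dixmier and Malliavin \cite{DM}, every element of $\scrH$ is a finite sum of products $a*b$. Regarding $X\in\frg$ and $k\in K$ as distributions on $G$, we have
\[
X\cdot(a*b)=[X*a,\,b]+[b*X,\,a],\qquad k\cdot(a*b)-a*b=[k*a,\,b*k^{-1}]+[b,a].
\]
So (3) implies (4).
\end{proof}

For example, suppose that $G$ is connected and has the same rank as $K$. By \cite{Re} and \cite{HMS}, an irreducible Harish-Chandra module $X$ has an index function $f_X$ such that
\[
\Theta_Y(f_X)=\sum_i(-1)^i\dim\mathrm{Ext}^i(X,Y)
\]
for all irreducible $Y$. By Corollary \ref{comm}, this property determines $f_X$ in $\scrH/[\scrH,\scrH]$, as it does for $p$-adic groups.

Condition (2) has an analogue in every degree. Let $P=LN$ be as in Lemma \ref{constant}, let $\pi$ be an irreducible tempered representation of $L$, and let $\eta\in\Lambda^n\fra_L^*$. For a cycle $c$, put $\Theta_{\pi,\eta}(c)=\Theta_\pi((c_\eta)^P)$. By Lemma \ref{constant} and the Weyl integration formula, this number depends only on $\Phi(c)$.

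\begin{cor}
The space $H_n(G,\Cc(G))\simeq\HH_n(\scrH)$ is Hausdorff, and the linear forms $\Theta_{\pi,\eta}$ separate its points. It is non-zero if and only if $n$ is at most the real rank of $G$.
\end{cor}

\begin{proof}
The maps $\Phi(\cdot,\gamma)$ are continuous, and they separate points by Theorem \ref{injective}. If all the $\Theta_{\pi,\eta}(c)$ vanish, then the orbital integrals of all the $(c_\eta)^P$ vanish, by Corollary \ref{comm} for $L$. Lemma \ref{constant} then gives $\Phi(c)=0$. Finally, $\scrC_n(T)$ is zero if $n>\dim\fra$. It is non-zero otherwise, as one sees by symmetrizing a function supported near a regular point with trivial stabilizer in $N_G(T)/T$.
\end{proof}

\section{Appendix: complexes of Fr\'echet spaces}

In this appendix complexes are bounded, their terms are Fr\'echet spaces, and maps are continuous. By the open mapping theorem, a finite dimensional homology space is Hausdorff, and the connecting maps of a short exact sequence of complexes are continuous.

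If $\mathcal A$ is a nuclear Fr\'echet space, the functor $\mathcal A\hot-$ is exact on Fr\'echet spaces \cite{Gr}. So for a complex $C$ whose homology is Hausdorff in all degrees,
\begin{equation}\label{tensor}
H_n(\mathcal A\hot C)=\mathcal A\hot H_n(C).
\end{equation}
Taking for $\mathcal A$ the holomorphic functions on a half-plane, exactness also shows that holomorphic functions lift along surjections of Fr\'echet spaces.

\begin{lemma}\label{three}
Let $0\to C'\to C\to C''\to0$ be an exact sequence of complexes, with connecting map $\delta$. If $H_n(C'')$ and $H_n(C')/\delta H_{n+1}(C'')$ are Hausdorff, then so is $H_n(C)$.
\end{lemma}

\begin{proof}
The cycles of $C_n$ whose class in $H_n(C'')$ is zero form a closed subspace $Z$. Let $Z'$ be the space of cycles of $C'_n$. The map $Z'\oplus C_{n+1}\to Z$, $(a,b)\mapsto a+\partial b$, is surjective, hence open. The class of $a$ in $H_n(C')/\delta H_{n+1}(C'')$ depends only on $a+\partial b$, and is therefore a continuous function on $Z$. Its kernel is the space of boundaries, which is thus closed.
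\end{proof}

\begin{defi}
A complex with an endomorphism $E$ is \emph{positive} if each of its homology spaces is Hausdorff and is the topological product of finite dimensional generalized eigenspaces of $E$, with distinct eigenvalues in $\frac12\bbZ_{>0}$.
\end{defi}

\begin{lemma}\label{positive}
Assume that all maps below commute with $E$.
\begin{enumerate}
\item Let $C$ be the projective limit of surjections $C^{k+1}\to C^k$, with $C^0=0$. Suppose that the kernel of $C^{k+1}\to C^k$ has finite dimensional homology, with eigenvalues of $E$ in $k+\frac12\bbZ_{>0}$. Then $C$ is positive.
\item An extension of positive complexes is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The spaces $H_n(C^k)$ are finite dimensional, so they satisfy the Mittag-Leffler condition. Hence $H_n(C)\to\varprojlim H_n(C^k)$ is a continuous bijection. The source is therefore Hausdorff, and the map is an isomorphism of Fr\'echet spaces. The generalized eigenspace of $H_n(C^k)$ for $\mu$ is independent of $k$ once $k\geq\mu$. This gives the product decomposition.

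(2) A countable product of lines is the full dual of a vector space of countable dimension, and a continuous map between two such products is a transpose. Such a map has closed image, and its kernel and cokernel are again products of lines. This applies to $\delta$, so Lemma \ref{three} shows that $H_n(C)$ is Hausdorff. It is an extension of two products of lines, and this extension splits by the Hahn-Banach theorem. On the continuous duals of these two spaces, $E$ is locally finite, with finite dimensional generalized eigenspaces and eigenvalues in $\frac12\bbZ_{>0}$. The same then holds on the dual of $H_n(C)$, and transposing gives the product decomposition.
\end{proof}

\end{document}
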